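# Wess–Zumino–Witten functional and perfect screening for the neutral modes of Jain's states

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider the $n$ component Hall fluid with $K_{IJ}=\delta_{IJ}+2p$, whose ground state solves a Knizhnik–Zamolodchikov equation with $\hat U(1)\otimes\hat{SU}(n)$ symmetry. On the sphere, for every $n$ and $p$, we prove that the expectation value of a position dependent $SU(n)$ rotation converges to the exponential of the level one Wess–Zumino–Witten functional. In particular the neutral densities become Gaussian free fields and obey the perfect screening sum rule. No screening, gap or decay of correlations is assumed. The proof rests on a uniqueness theorem for representations of the current group with fractional level.

---

A trial wave function for the fractional quantum Hall effect can be read in two ways. Its analytic part is a correlator of a chiral conformal field theory, and its squared modulus is the Boltzmann weight of a plasma$^1$. The first reading exposes a symmetry. This symmetry is expected to govern physical expectation values provided that the plasma screens.

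For the multicomponent states of Halperin$^2$ at the fillings of Jain's sequences$^3$ the first reading is well established. The $SU(2)$ structure of the two component case goes back to Balatsky and Fradkin$^4$. De Martino and Musto$^5$ characterized the ground state for general $n$ by a Knizhnik–Zamolodchikov (KZ) equation$^6$. They found in it a $\hat U(1)\otimes\hat{SU}(n)$ algebra, whose $\hat{SU}(n)$ factor is globally neutral. Solutions at higher level were later obtained from a matrix model$^7$.

The second reading has, to our knowledge, remained a hypothesis. The sum rules for the component densities are derived by assuming screening$^8$ or, most recently, from an effective Chern–Simons theory$^9$. Screening is also the hypothesis of the analysis of edge state inner products in ref. 10. Gaussian fluctuations have been proved for free fermions$^{11}$ and for the one component plasma$^{12}$, but these results do not cover the relative motion of interacting components. Nor is the issue a formality. Exchanging the labels of two distant particles creates a pair of charges with bare weight $|z|^{-4}$, exactly at the Kosterlitz–Thouless borderline$^{13}$.

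In this paper we remove the hypothesis for the neutral modes, and determine all their correlations at the scale of the system, including the non abelian ones.

Let $n\ge2$, $p\ge0$ and $N=nM$. On the sphere with flux $N_\Phi=M-1+2p(N-1)$ the state is

$$\Psi_N=\det\big[z^je_I\big]\prod_{i<i'}(z_i-z_{i'})^{2p}.\tag{1}$$

The first factor is the Slater determinant of the orbitals $z^je_I$, where $0\le j<M$ and $e_1,\dots,e_n$ is the standard basis of $\mathbb C^n$. The components of $\Psi_N$ are the functions $\chi_K=\prod(z_i^I-z_j^J)^{K_{IJ}}$ that solve the KZ equation of ref. 5. We normalize $\Psi_N$ with the measure $\prod_i(1+|z_i|^2)^{-N_\Phi-2}d^2z_i$.

For matrix valued functions we put

$$J(f)=\sum_if(z_i)^{(i)},\qquad U(g)=\bigotimes_ig(z_i),\tag{2}$$

$$b(g)=\bar\partial g\,g^{-1},\qquad\langle\beta,\beta'\rangle=\frac1\pi\int{\rm tr}\,\beta^\dagger\beta'\,d^2z.\tag{3}$$

If $g_t$ is a path from $1$ to $g$, the level one Wess–Zumino–Witten functional$^{14}$ is

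$$W(g)=\frac1\pi\int_0^1dt\int{\rm tr}\big[\partial(\dot g_tg_t^{-1})\,b(g_t)\big]\,d^2z.\tag{4}$$

It depends only on the homotopy class of the path.

**Theorem.** *For all $n\ge2$, $p\ge0$ and every smooth $g:S^2\to SU(n)$,*

$$\lim_{N\to\infty}\langle\Psi_N,U(g)\Psi_N\rangle=e^{W(g)}.\tag{5}$$

*All mixed moments of the operators $J(f)$, with $f$ smooth and traceless, converge to those generated by $e^W$.*

The idea of the proof is the following. The cyclotron motion of the particles provides a set of free oscillators, which accounts for a fraction $1/(2np+1)$ of the level. What remains has fractional level, so that no small spin texture can carry zero spin. From many such textures we construct further oscillators, until the level is exhausted.

We first need a scale invariant norm on test functions. Let $\zeta$ be radial, with $\hat\zeta$ smooth, real and supported in an annulus, and with $\int_0^\infty\hat\zeta(\ell k)^2d\ell/\ell=1$. Put $\zeta_\ell=\ell^{-2}\zeta(z/\ell)$ and

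$$\|f\|=|f(\infty)|+\int_0^\infty\ell^{-3}\|\zeta_\ell*f\|_{L^1}\,d\ell.$$

This is a norm on the Besov space $\mathcal B=\mathbb C\oplus\dot B^2_{1,1}(\mathbb R^2)$, invariant under translations and dilations. We use the following standard facts$^{15}$. The space $\mathcal B$ is a separable Banach algebra of continuous functions on the sphere. The subspace $\mathbb C\oplus C_c^\infty$ is dense, $\|\nabla f\|_{L^2}\le C\|f\|$, and

$$\|f\|\le C\sum_{j\le3}\int|\nabla^jf|\,d^2z.\tag{6}$$

By scale invariance, eq. 6 may be applied separately on each annulus of a dyadic partition. In particular $C^\infty(S^2)\subset\mathcal B$.

The function $u(z)=(1+|z|^2)^{-1}$ has the positive Fourier transform $2\pi K_0(|k|)$, so $\zeta=\zeta'*u$ with $\zeta'$ a Schwartz function. The formula $f-f(\infty)=\int\zeta_\ell*\zeta_\ell*f\,d\ell/\ell$ then gives

$$f=f(\infty)+\int u\Big(\frac{z-a}{\ell}\Big)\,dm(a,\ell),\qquad\int|dm|\le C\|f\|.\tag{7}$$

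Consider the group of $SU(n)$ valued matrices with entries in $\mathcal B$, and let $G$ be the universal covering of its identity component. Its elements are represented by paths starting at $1$, and paths with disjoint supports commute. Let $G_0$ be the dense subgroup generated by exponentials of constant functions and of $C_c^\infty$ functions.

A *state* is a function $\omega(g)=\langle\psi,U(g)\psi\rangle$, where $U$ is a continuous unitary representation of $G$ with cyclic unit vector $\psi$. We write $U(e^f)=e^{J(f)}$ and extend $J$ complex linearly.

A *line field* is a rank one orthogonal projector $q$ with entries in $\mathcal B$, and we put $J_q=J(q-1/n)$. We call $q$ holomorphic if its range is spanned by a polynomial vector $w(z)$ without zeros. The sign of the topological degree is chosen so that $\deg q=\deg w$ in this case.

For $0\le\lambda\le1$ let $\mathcal S_\lambda$ be the set of states with the following properties.

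- **(S1)** $e^{2\pi iJ_q}=e^{-2\pi i\lambda\deg q}$ for every line field.
- **(S2)** For holomorphic $q$, the vector $\psi$ lies in the spectral subspace $J_q\ge-\lambda\deg q$.
- **(S3)** The map $f\mapsto U(e^f)\psi$ extends holomorphically to all traceless $f$ with $\|f\|<r$. The extension is denoted by $\psi_k$, with $k=e^f$.

The number $r>0$ depends only on $n$ and is fixed in Lemma 2. The set $\mathcal S_\lambda$ is convex and invariant under translations and dilations.

Constant rotations fix $\psi$. Indeed the operators $J_q$ associated with a constant orthonormal frame commute, add up to zero, and are nonnegative on $\psi$.

By analytic continuation $U(g)\psi_k=\psi_{gk}$ for $g$ near $1$. The vectors $U(g)\psi$ and their integrals over compact families are analytic vectors$^{16}$. Every $v$ in their span $\mathcal D$ satisfies $\|J(f)v\|\le C_v\|f\|$.

The extended symmetry of the wave function enters through the fact that $\Psi_N$ defines a state $\omega_N\in\mathcal S_1$. Properties (S1) and (S3) are evident, since $J_q+M$ counts the particles whose internal state lies along $q$. If $w$ has degree $d\le M$, we can choose a basis of the occupied orbitals that contains $z^jw$ for $0\le j<M-d$. Every term of the determinant then has at least $M-d$ particles along $q$. The Jastrow factor is a scalar, so (S2) follows.

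Property (S2) is a stability inequality of Hilbert–Mumford type. As in ref. 17, it can be used to control the norm along a complex orbit. For a complex gauge transformation $k$, let $q^k=kqk^\dagger/{\rm tr}\,kqk^\dagger$.

**Lemma 1.** *Let $v\in\mathcal D$ lie in the subspace $J_q\ge j$. Let $k=e^{tf}$, and let $v_k$ be the continuation of $U(k)v$. For small $t$ the vector $v_k$ lies in the subspace $J_{q^k}\ge j$. This persists on any interval on which $e^{i\theta J_{q^k}}v_k$ is analytic in $t$.*

*Proof.* For small $t$ write $k=Ve^{f'}$, where $V$ is the direct unitary rotation taking $q$ to $q^k$ and $(1-q)f'q=0$. The operator $J(f')$ does not lower $J_q$, which proves the first statement. By (S1) the conclusion says that certain Fourier coefficients in $\theta$ vanish, and so it continues analytically. ∎

**Lemma 2.** *If $r$ is small enough, every state in $\mathcal S_\lambda$ satisfies*

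$$\|\psi_{e^f}\|\le e^{C\lambda\|f\|},\qquad\|f\|<r,\tag{8}$$

*with $C$ depending only on $n$.*

*Proof.* For $k=e^f$ with $\psi_k\ne0$, consider the bounded functional $\mu(f')=\langle\psi_k,J(f')\psi_k\rangle/\|\psi_k\|^2$.

The holomorphic line fields of degree at most one have uniformly bounded norm, since those of each degree differ by translations, dilations and constant rotations. For such fields $\|q^k-q\|\le Cr$, and Lemma 1 gives

$$\mu(q-1/n)\ge-s,\qquad s=\lambda+Cr\|\mu\|.$$

For constant $q$, summing over a frame gives $|\mu(q-1/n)|\le ns$.

Now let $e,e'$ be orthonormal. The average of the projectors on the two lines $\pm(z-a)e+\ell e'$ is

$$ee^\dagger+u\Big(\frac{z-a}\ell\Big)(e'e'^\dagger-ee^\dagger).$$

Exchanging $e$ and $e'$, we find that $\mu$ of the second term is at most $Cs$ in modulus. By eq. 7, $\|\mu\|\le Cs$. For small $r$ this implies $\|\mu\|\le C\lambda$. Integrating $\frac d{dt}\log\|\psi_{e^{tf}}\|={\rm Re}\,\mu(f)$ proves eq. 8. ∎

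Cauchy's estimates now bound all moments of $J(f)$ uniformly on $\mathcal S_\lambda$, so its elements are equicontinuous. Properties (S1) and (S2) pass to pointwise limits. So does (S3), by Vitali's theorem applied to the kernels $\langle\psi_k,\psi_{k'}\rangle$. Hence $\mathcal S_\lambda$ is compact, and pointwise convergence in it implies convergence of moments.

For $\lambda=0$, eq. 8 applied to $\pm f$ with $f$ Hermitian gives $J(f)\psi=0$. Therefore $\mathcal S_0=\{1\}$.

We next explain how to lower the level. From eq. 4 one obtains the Polyakov–Wiegmann identity$^{14}$

$$W(g^{-1}g')=\overline{W(g)}+W(g')+\langle b(g),b(g')\rangle.\tag{9}$$

It shows that $e^{\delta W}$ is a state for every $\delta\ge0$, in which the vectors $U(g)\psi$ are coherent states of free oscillators. This is a chiral version of the energy representation$^{18}$.

For a line field, $\bar\partial q=\beta_++\beta_-$ with $\beta_+=q\,\bar\partial q\,(1-q)$ and $\beta_-=(1-q)\bar\partial q\,q$. Put $d_\pm=\langle\beta_\pm,\beta_\pm\rangle$. Then $d_+-d_-=\deg q$, and $d_-=0$ if $q$ is holomorphic. Since $b(e^{i\theta q})=(e^{i\theta}-1)\beta_++(1-e^{-i\theta})\beta_-$, eq. 4 gives

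$$W(e^{i\theta(q-1/n)})=d_+(e^{i\theta}-1-i\theta)+d_-(e^{-i\theta}-1+i\theta).\tag{10}$$

**Lemma 3.** *Let $\omega\in\mathcal S_\lambda$ and $0\le\delta\le\lambda$. If the kernel*

$$\omega(g^{-1}g')\,e^{-\delta\langle b(g),b(g')\rangle}\tag{11}$$

*is positive semidefinite on $G_0$, then $\omega'=\omega e^{-\delta W}$ belongs to $\mathcal S_{\lambda-\delta}$.*

*Proof.* By eq. 9 and continuity, $\omega'$ is a state. The element $e^{2\pi i(q-1/n)}$ is central, so (S1) follows from eq. 10.

For holomorphic $q$ of degree $d$, property (S2) says that $e^{i\theta\lambda d}\omega(e^{i\theta(q-1/n)})$ has no negative Fourier modes. Passing to $\omega'$ and $\lambda-\delta$ multiplies this function by $\exp[-\delta d(e^{i\theta}-1)]$, which preserves the property.

Finally write $\psi=\psi'\otimes\Omega$, where $\psi'$ and $\Omega$ represent $\omega'$ and $e^{\delta W}$. The vectors $e^{-\delta W(k)}(1\otimes\langle\Omega|)\psi_k$ provide the extension required by (S3). ∎

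Let us show that every limit point $\omega$ of the $\omega_N$ satisfies the hypothesis of Lemma 3 with $\delta_0=1/(2np+1)$.

We first check, by the usual energy argument, that the total density becomes uniform. On the unit sphere $|\chi_K|^2$ defines a probability density $e^{-H}/Z$ with respect to the normalized uniform measure. Here

$$H=-\sum_{i<j}K_{ij}\log|x_i-x_j|^2,$$

and $K_{ij}$ is the entry of $K$ for the labels of the two particles.

Let $c_l(\epsilon)$ be the Legendre coefficients of $-\log(|x-x'|^2+\epsilon)$. Expanding in powers of $x\cdot x'$ shows that for $l\ge1$ they are positive and increase as $\epsilon\to0$. Also $c_0(\epsilon)\to c_0(0)$. Jensen's inequality gives $Z\ge\exp[-c_0(0)\sum_{i<j}K_{ij}]$. Since $K$ is positive definite, for $l\ge1$ and $\epsilon\le1$ we have

$$H\ge c_0(\epsilon)\sum_{i<j}K_{ij}+C_l^{-1}\Big|\sum_iY_{lm}(x_i)\Big|^2-C_\epsilon N.$$

Taking $\epsilon$ small, we conclude that $N^{-1}\sum_iY_{lm}(x_i)\to0$ in probability.

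Let $P$ be the projector on the lowest Landau level, and put $T_f=PfP$. For smooth functions one has, in operator norm$^{19}$,

$$T_fT_{f'}=T_{ff'}-N_\Phi^{-1}T_{(1+|z|^2)^2\partial f\bar\partial f'}+O(N_\Phi^{-2}).$$

For $g,g'\in G_0$ put $m=(1+|z|^2)^2g'^\dagger b(g)^\dagger b(g')g'$. The Gram matrix of the vectors $P^{\otimes N}U(g)\Psi_N$ is then

$$\langle\Psi_N,(T_{g^\dagger}T_{g'})^{\otimes N}\Psi_N\rangle=\langle\Psi_N,U(g^{-1}g')\,e^{-J(m)/N_\Phi}\Psi_N\rangle+O(N^{-1}).$$

The operator $J(m)/N_\Phi$ is uniformly bounded. On $\Psi_N$, the contribution of the traceless part of $m$ tends to zero by Lemma 2. The contribution of the trace tends to $\delta_0\langle b(g),b(g')\rangle$, because the density is uniform and $N/nN_\Phi\to\delta_0$. Thus the kernel in eq. 11 is a limit of Gram matrices, and

$$\omega e^{-\delta_0W}\in\mathcal S_{1-\delta_0}.$$

The theorem is therefore a consequence of the following uniqueness statement.

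**Proposition.** *For $0\le\lambda<1$, the only possible element of $\mathcal S_\lambda$ is $e^{\lambda W}$.*

The restriction on $\lambda$ is essential, as the states $\omega_N\in\mathcal S_1$ show. From now on $0<\lambda<1$.

The proof uses operators concentrated at small scales. We call

$$Y=\int d\sigma(h)\,U(h)$$

*localized* if $\sigma$ is a finite complex measure on endpoints of paths $h_t$ satisfying

$$|\nabla^j(h_t-1)|\le C(1+|z|)^{-3},\qquad j\le3.$$

A *localized family* $Y_{a,\ell}$ is obtained by replacing $h(z)$ with $h((z-a)/\ell)$. The measure may depend measurably on $a$ and on $\ell$, provided its total variation and the constant $C$ remain bounded.

**Lemma 4.** *Let $\varphi$ be bounded with compact support, and let $\ell\to0$.*

*(i) For any measurable $k(a)\in SU(n)$,*

$$\int\varphi(a)\big[U(k(a))Y_{a,\ell}U(k(a))^{-1}-Y_{a,\ell}\big]d^2a\to0\quad\text{strongly.}$$

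*(ii) If $U$ is irreducible, then*

$$\int\varphi(a)\big[Y_{a,\ell}-\langle\psi,Y_{a,\ell}\psi\rangle\big]d^2a\to0\quad\text{weakly.}$$

*Proof.* In (i) it suffices to act on $v\in\mathcal D$. By eq. 6 we may also assume that the paths are supported in a fixed disc.

Let $\chi\in C_c^\infty$ equal one near the origin, and put $\chi_{a,\eta}=\chi((z-a)/\eta)$. For a constant traceless matrix $\tau$, the function $a\mapsto J(\chi_{a,\eta}\tau)v$ is bounded uniformly in $\eta$. Its integral against a smooth compactly supported function of $a$ has norm $O(\eta^2)$. It therefore tends weakly to zero in $L^2(D)$, where $D$ is a disc containing the support of $\varphi$.

By Mazur's theorem, for any $\epsilon>0$ there is a convex combination $f_a$ of the $\chi_{a,\eta}$, supported in $|z-a|<\epsilon$, such that

$$\int_D\|J(f_a\tau)v\|^2d^2a\le\epsilon^2$$

for all $\tau$ in a basis. Write $k(a)=e^{\tau(a)}$ with $\tau(a)$ bounded and measurable, and put $V_a=U(e^{f_a\tau(a)})$. Then $\int_D\|(V_a-1)v\|^2d^2a\le C\epsilon^2$.

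For small $\ell$ the bracket in (i) equals $Z_a=V_aY_{a,\ell}V_a^{-1}-Y_{a,\ell}$. If $|a-a'|>2\epsilon$, then $V_a$ commutes with $Z_{a'}$, and

$$|\langle Z_{a'}v,Z_av\rangle|=\big|\langle Z_{a'}V_a^{-1}v,Y_{a,\ell}V_a^{-1}v\rangle-\langle Z_{a'}v,Y_{a,\ell}v\rangle\big|\le C\|(V_a-1)v\|.$$

The other pairs have measure $O(\epsilon^2)$. Hence $\limsup\|\int\varphi Z_av\,d^2a\|^2\le C\epsilon$, which proves (i).

For $g\in G_0$, eq. 6 shows that conjugating $Y_{a,\ell}$ by $U(g)$ and by the constant rotation $U(g(a))$ give asymptotically the same result on $\mathcal D$. By (i), every weak limit point of $\int\varphi Y_{a,\ell}d^2a$ commutes with $U(G_0)$. Schur's lemma gives (ii). ∎

We turn now to the role of the fractional level. By a *bubble* we mean a line field $\hat q$ spanned by $e+\Lambda(z)e'$, where $e,e'$ are orthonormal and $\Lambda:\mathbb C\to\mathbb C$ is real linear and invertible. Its degree is the sign of $\det\Lambda$.

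**Lemma 5.** *Let $\Phi\in\mathcal D$ be a unit vector with $J_{q_0}\Phi=j\Phi$. Let $q_0$ be smooth near the distinct points $a_1^0,\dots,a_m^0$, and let $\hat q_i$ be bubbles with $\hat q_i(\infty)=q_0(a_i^0)$, of which $m_\pm$ have degree $\pm1$. Suppose that line fields $q_{a,\ell}$ and unit vectors $\Phi_a$ depend continuously on $a=(a_1,\dots,a_m)$, and that*

$$\Big\|q_{a,\ell}-q_0-\sum_i\Big[\hat q_i\Big(\frac{z-a_i}\ell\Big)-\hat q_i(\infty)\Big]\Big\|+\|\Phi_a-\Phi\|\to0\tag{12}$$

*as $(a,\ell)\to(a^0,0)$. Then for some $(a,\ell)$, arbitrarily close to $(a^0,0)$, the vector $\Phi_a$ has a nonzero component in*

$$J_{q_{a,\ell}}\le j-\lambda m_+-(1-\lambda)m_-.$$

*Proof.* With an arbitrarily small change in norm, make each $\hat q_i$ constant outside a compact set. Next apply to $q_0$ and $\Phi$ a gauge transformation within $O(\rho)$ of $1$, so that $q_0=q_0(a_i^0)$ on the disc of radius $2\rho$ about $a_i^0$.

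For $|a_i-a_i^0|<\rho$ and small $\ell$, let $q_i$ be $q_0$ with the $i$-th bubble inserted, and let $q'$ contain all the bubbles. The elements $h_i(\theta)=e^{i\theta q_i}e^{-i\theta q_0}$ have disjoint supports, and

$$e^{i\theta J_{q'}}=\prod_iU(h_i(\theta))\;e^{i\theta J_{q_0}}.$$

Average the $a_i$ independently, with smooth densities supported in the discs of radius $\rho$.

Conjugation by $e^{i\phi J_{q_0}}$ acts on $h_i$ as a constant rotation. By Lemma 4(i), as $\ell\to0$ we may also average each $U(h_i(\theta))$ over this conjugation when it acts on $\Phi$. The factors are commuting contractions, so the replacements can be made one at a time. If $E_s$ are the spectral projectors of $J_{q_0}$, the $i$-th factor becomes

$${\rm Av}_{a_i}\sum_sE_s\,e^{i\theta(J_{q_i}-s)}E_s=\sum_\kappa e^{i\theta\kappa}\Gamma_i(\kappa),\qquad\kappa\in\mathbb Z-\lambda\deg\hat q_i.$$

The operators $\Gamma_i(\kappa)$ are positive, add up to one, and commute for different $i$. Thus $\langle\Phi,\prod_i\Gamma_i(\kappa_i)\Phi\rangle$ is the law of random variables $\kappa_1,\dots,\kappa_m$. They satisfy

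$$\mathbb E\,\kappa_i^2={\rm Av}_{a_i}\|J(q_i-q_0)\Phi\|^2\le C,$$

$$\sum_\kappa\kappa\,\Gamma_i(\kappa)\Phi=E_j\,J\big({\rm Av}_{a_i}(q_i-q_0)\big)\Phi=O(\ell^2).$$

The constant $C$ is uniform in the approximations. The second line implies $\mathbb E[\kappa_iF]=O(\ell^2)$ for every bounded function $F$ of the other variables.

Let $\ell$ tend to zero, then $\rho$, then the change made in the bubbles. Along a diagonal subsequence we obtain a limiting law in which each $\kappa_i$ has conditional mean zero given the others. No $\kappa_i$ can vanish, because $\lambda$ is not an integer. By induction on $i$, all the $\kappa_i$ are negative with positive probability. On that event

$$\sum_i\kappa_i\le-\lambda m_+-(1-\lambda)m_-.$$

By eq. 12, the characteristic function of $j+\sum\kappa_i$ is the limit of the averaged characteristic functions of $J_{q_{a,\ell}}$ in $\Phi_a$. All these variables take values on the same lattice, so the conclusion follows. ∎

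We shall apply this to line fields which, in a smooth local frame, have the form $(1,R(z)/\ell)$, where $R$ has finitely many nondegenerate zeros $a_i$ and $1/R$ is bounded near infinity. The field $q_0$ is the second vector of the frame.

To verify eq. 12, note that at distance $s\ge\ell$ from a zero the field differs from $q_0$ by $O(\ell/s)$. Replacing $R$ and the frame by their leading Taylor terms makes a relative error $O(s)$, and the same estimates hold for the scaled derivatives. By eq. 6, the core and each of the $O(\log1/\ell)$ surrounding dyadic annuli contribute $O(\ell)$. In our applications the remaining region also contributes $O(\ell)$, since the functions involved approach their limits at infinity as $|z|^{-1}$, with the corresponding decay of derivatives. Smooth dependence of the data on $a$ adds an error $O(|a-a^0|)$.

For a polynomial $Q$ of degree $6$, put

$$w=e_1+Qe_2,\qquad w^\perp=-\bar Qe_1+e_2,\qquad\gamma(R)=R\,\frac{w^\perp w^\dagger}{|w|^4}.$$

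Let $q$ be the line field spanned by $w$. Let $\Phi_Q\in\mathcal D$ be the component of $\psi$ with $J_q=-6\lambda$, the lowest value allowed by (S2).

The operator $J(\gamma(R))$ lowers $J_q$ by one. A polynomial variation $\dot w$ of degree at most $6$ rotates $q$ with generator $\gamma(R)-\gamma(R)^\dagger$, where $R=\dot w_2-Q\dot w_1$. Differentiating the statement that $\psi$ has no component with $J_q=-6\lambda-1$, we obtain

$$J(\gamma(R))\Phi_Q=0\qquad\text{for every polynomial }R\text{ of degree}\le12.\tag{13}$$

The decisive point is that this fails for the simplest non holomorphic $R$.

**Lemma 6.** *For every state in $\mathcal S_\lambda$ there is a $Q$ of degree $6$ such that $J(\gamma(\bar zQ))\Phi_Q\ne0$.*

*Proof.* First apply Lemma 5 with $Q=\ell^{-1}\prod_{i=1}^6(z-a_i)$, $q_0=e_2e_2^\dagger$ and $\Phi=\psi$. Here $j=0$ and $m_+=6$. We obtain a polynomial $Q$ with simple zeros for which $\Phi_Q\neq0$.

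Suppose that the lemma is false. Then eq. 13 extends to all

$$R=R_0(z)+\bar zQ(z),\qquad\deg R_0\le12,$$

for every $Q$ of degree $6$. The transformations $e^{t\gamma(R)}=1+t\gamma(R)$ fix $\Phi_Q$. By Lemma 1, for every $\ell>0$ the line field $q'$ spanned by $w+\ell^{-1}Rw^\perp/|w|^2$ satisfies

$$J_{q'}\ge-6\lambda\quad\text{on }\Phi_Q.\tag{14}$$

Choose $R=(\bar z-\bar c)Q+\eta z^{12}$, with $Q(c)\ne0$ and $\eta>0$ small. Its zeros are nondegenerate, and they are the following:

- one near $c$, with negative Jacobian;
- six near the zeros of $Q$, with positive Jacobian;
- seven of size $\eta^{-1/5}$, with positive Jacobian.

The last group is found by rescaling $z$, which reduces the equation at leading order to $y^6(\bar y+y^6)=0$.

These fourteen zeros $a_i$ can be moved independently by varying $R_0$ and $Q$. To see this it suffices to show that $\delta R_0+\bar z\,\delta Q$ takes arbitrary values at the $a_i$. The variations $\delta R_0$ already fill the hyperplane $\sum_iy_i/\Pi'(a_i)=0$, where $\Pi=\prod(z-a_i)$.

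Suppose that all the variations $\bar z\,\delta Q$ also lay in this hyperplane. Then $\sum_i\bar a_ia_i^j/\Pi'(a_i)=0$ for $j\le6$, so the polynomial $X$ interpolating $\bar z$ at the $a_i$ has degree at most $6$. The polynomial $R_0+XQ$ then has degree at most $12$ and fourteen zeros, and it vanishes. This is impossible, because $Q$ does not divide $z^{12}$.

By the implicit function theorem we may therefore apply Lemma 5, with $\Phi_a$ the normalized vector $\Phi_Q$ and with $q_0$ spanned by $w^\perp$. The sum $q+q_0$ is a constant matrix commuting with $q$, so $(J_q+J_{q_0})\Phi_Q=0$ and $j=6\lambda$. With $m_+=13$ and $m_-=1$ we find a component with

$$J_{q'}\le6\lambda-13\lambda-(1-\lambda)=-6\lambda-1,$$

contrary to eq. 14. ∎

We can now construct the additional oscillators.

**Lemma 7.** *There is an $\epsilon>0$, depending only on $n$ and $\lambda$, such that the kernel in eq. 11 is positive semidefinite for all $\omega\in\mathcal S_\lambda$ and $0\le\delta\le\epsilon$.*

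*Proof.* By the Krein–Milman theorem it suffices to treat extreme points. For these $U$ is irreducible, since projecting $\psi$ on an invariant subspace preserves (S1)–(S3).

We begin by producing localized operators that annihilate $\psi$. With $q$ as in Lemma 6, put

$$A=\frac1{2\pi}\int_0^{2\pi}e^{i\theta(6\lambda+1)}\,U\big(e^{i\theta q}e^{-i\theta q(\infty)}\big)\,d\theta.$$

Its paths approach $1$ as $|z|^{-6}$, and $A\psi=0$ by (S2).

For a localized operator with this decay, and a traceless linear function $F=zB_1+\bar zB_2$, define

$$Y[F]=\int d\sigma(h)\,U(h)\,J(F-h^{-1}Fh).$$

Let $\tau_0={\rm diag}(1,-1,0,\dots,0)$, and let $F$ be $z\tau_0$ or $\bar z\tau_0$. Put $F_+=qF(1-q)$ and $F_-=(1-q)Fq$. Then

$$A[F]\psi=\frac1{2\pi}\int_0^{2\pi}e^{i\theta(J_q+6\lambda+1)}J\big((1-e^{-i\theta})F_++(1-e^{i\theta})F_-\big)\psi\,d\theta=J(F_-)\Phi_Q,$$

where the last equality uses (S2). Since $(1-q)\tau_0q=-2\gamma(Q)$, eq. 13 gives $A[z\tau_0]\psi=0$. By Lemma 6, $A[\bar z\tau_0]\psi\ne0$ for a suitable $Q$.

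This last vector lies in the closed span of the $U(h)\psi$, where $h$ is smooth, compactly supported and acts only on $e_1,e_2$. Hence for one such $h$,

$$\rho=\langle\psi,U(h)A[\bar z\tau_0]\psi\rangle\ne0.$$

Let $Y$ be the average of $U(h)A$ under conjugation by constant diagonal matrices. Since $A\psi=0$, we have $(U(h)A)[F]\psi=U(h)A[F]\psi$. The average removes the off diagonal part of $F$, and the diagonal matrices that commute with the $SU(2)$ block do not contribute. Consequently

$$Y\psi=0,\qquad\langle\psi,Y[F]\psi\rangle=\tfrac12\rho\,{\rm tr}(\tau_0B_2).$$

The number $\rho$ depends continuously on the state. By compactness there are finitely many pairs $(Q,h)$ and a number $c>0$ such that $|\rho|\ge c$ for at least one pair, in every state of $\mathcal S_\lambda$. Apply this to all translates and dilates of $\omega$. At each $(a,\ell)$ choose the first admissible pair, divide by $\rho$, and conjugate by constant rotations.

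Let $\tau$ run over a basis of traceless Hermitian matrices conjugate to $\tau_0$. We obtain localized families, with decay $|z|^{-6}$ and bounds depending only on $n$ and $\lambda$, such that

$$Y^\tau_{a,\ell}\psi=0,\qquad\langle\psi,Y^\tau_{a,\ell}[F]\psi\rangle=\frac\ell\pi{\rm tr}(\tau B_2)\tag{15}$$

for $F=(z-a)B_1+(\bar z-\bar a)B_2$. For a smooth compactly supported $\beta=\sum_\tau\varphi_\tau\tau$ define

$$\alpha_\ell(\beta)=\frac1\ell\sum_\tau\int\overline{\varphi_\tau(a)}\,Y^\tau_{a,\ell}\,d^2a.$$

Let us compute the limit of this operator. For $g\in G_0$, the linear Taylor term of $g(z)g(a)^{-1}$ at $a$ is a function $F_a$ with $B_2=b(g)(a)$. Write $U(h)U(g)=U(g)U(g^{-1}hg)$ and expand. We find

$$Y^\tau_{a,\ell}U(g)\psi=U(g)U(g(a))^{-1}Y^\tau_{a,\ell}[F_a]\psi+O(\ell^2).$$

The remainder is controlled by eq. 6, since in the rescaled variable $y$ its integrand is at most $C\ell^2(1+|y|)^{-4}$.

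The vector $\ell^{-1}Y^\tau_{a,\ell}[F_a]\psi$ is uniformly approximated by localized families acting on $\psi$: replace $J(f)$ with $(U(e^{sf})-1)/s$ for small $s$. Recall also that $U(g(a))\psi=\psi$. Lemma 4(ii) and eq. 15 then show that $\alpha_\ell(\beta)U(g)\psi$ is bounded and converges weakly. Its limit defines an operator on the span $\mathcal D_0$ of $U(G_0)\psi$:

$$\alpha(\beta)U(g)\psi=\langle\beta,b(g)\rangle\,U(g)\psi.\tag{16}$$

We next bound the adjoint. Take two paths of scale $\ell$ centred at $a$ and $a'$. By eq. 6, their group commutator is within $C(1+|a-a'|/\ell)^{-6}$ of $1$. Integrating over $a$ and $a'$ gives

$$\|[\alpha_\ell(\beta),\alpha_\ell(\beta)^\dagger]v\|\le C_v\langle\beta,\beta\rangle,\qquad v\in\mathcal D_0.$$

Hence $\alpha_\ell(\beta)^\dagger v$ is bounded and converges weakly to $\alpha(\beta)^\dagger v$. Since $\alpha_\ell(\beta)\psi=0$, Lemma 2 gives

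$$\Sigma(\beta,\beta)\le C_1\langle\beta,\beta\rangle,\qquad\Sigma(\beta,\beta'):=\langle\alpha(\beta)^\dagger\psi,\alpha(\beta')^\dagger\psi\rangle,\tag{17}$$

where $C_1$ depends only on $n$ and $\lambda$. In particular $\alpha(\beta)$ is closable, and its closure satisfies eq. 16 for all $g\in G$.

The form $\Sigma$ is strictly positive. If $\Sigma(\beta,\beta)=0$, then $\langle\beta,b(g)\rangle\omega(g)=0$ for all $g$. Differentiating at $g=1$ shows that $\beta^\dagger$ is holomorphic, so that it vanishes.

It remains to establish the canonical commutation relations. If $h$ has scale $\ell$ and centre $a$, then

$$\langle\beta,b(h^{-1}g)\rangle=\langle\beta,b(g)\rangle+\ell\,c_\beta(a,h)+O(\ell^2),\tag{18}$$

where $c_\beta$ is bounded and independent of $g$. Thus on $\mathcal D_0$ the commutator $[\alpha(\beta),\alpha_\ell(\beta')^\dagger]$ equals the integral of a localized family, up to $O(\ell)$. By Lemma 4(ii) its weak limit is a scalar, and evaluation on $\psi$ gives

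$$[\alpha(\beta),\alpha(\beta')^\dagger]=\Sigma(\beta,\beta').\tag{19}$$

We check that this identity can be iterated. Restrict $\beta$ to a finite dimensional space $E$, and complete $\mathcal D_0$ in the graph norms of all products of the $\alpha(\beta)$. These products are jointly closable, because each factor is closable and preserves $\mathcal D_0$.

By eq. 18, every such product applied to $\alpha_\ell(\beta')^\dagger v$ remains bounded. Closed graphs are weakly closed, so $\alpha(\beta')^\dagger v$ belongs to the completion. Eq. 19 makes $\alpha(\beta')^\dagger$ continuous in the graph norms. Both sets of operators therefore act on the completion and satisfy eq. 19 there. In particular $\|(\alpha^\dagger)^mv\|\le C^m\sqrt{m!}$ for $m\ge1$ and $v\in\mathcal D_0$.

Finally take $g_1,\dots,g_s\in G_0$, put $b_i=b(g_i)$, and let $E$ be the span of the $b_i$. On $E$ write $\Sigma(\beta,\beta')=\langle\beta,S\beta'\rangle$, so that $0<S\le C_1$ by eq. 17. By eqs. 16 and 19, the vectors

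$$\exp[-\alpha(S^{-1}b_i)^\dagger]\,U(g_i)\psi$$

have the Gram matrix $\omega(g_i^{-1}g_j)\exp[-\langle b_i,S^{-1}b_j\rangle]$. For $\delta\le1/C_1$, multiply it entrywise by the positive semidefinite matrix $\exp\langle b_i,(S^{-1}-\delta)b_j\rangle$. Schur's product theorem proves the lemma with $\epsilon=1/C_1$. ∎

The proposition now follows. Given $\omega\in\mathcal S_\lambda$, let $\delta$ be the largest number in $[0,\lambda]$ for which the kernel in eq. 11 is positive semidefinite. By Lemma 3, $\omega e^{-\delta W}\in\mathcal S_{\lambda-\delta}$. If $\delta<\lambda$, Lemma 7 applied to this state contradicts the maximality of $\delta$. Hence $\delta=\lambda$, and $\omega e^{-\lambda W}\in\mathcal S_0=\{1\}$. ∎

Every limit point of the $\omega_N$ is therefore $e^{\delta_0W}e^{(1-\delta_0)W}=e^W$. Every smooth map $S^2\to SU(n)$ is connected to the identity, since $\pi_2(SU(n))=0$. The compactness of $\mathcal S_1$ completes the proof of the theorem. ∎

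Let us spell out the physical content of eq. 5. For diagonal $f$ one has $W(e^f)=\frac1{8\pi}\int{\rm tr}(\nabla f)^2d^2z$. Thus, for smooth real functions with $\sum_If_I=0$, the variable $\sum_{I,i}f_I(z_i^I)$ converges without any rescaling to a centred Gaussian of variance

$$\frac1{4\pi}\sum_I\int|\nabla f_I|^2\,d^2z.$$

Since $K^{-1}$ is the identity on neutral vectors, this is the perfect screening sum rule of refs. 8 and 9 in the neutral channel, for each fixed multipole on the sphere.

The non abelian structure appears at the next order:

$$\langle J(f_1)J(f_2)J(f_3)\rangle\to\frac1\pi\int{\rm tr}\big(\partial f_1\,[f_2,\bar\partial f_3]\big)\,d^2z.$$

By eq. 10, the number of particles aligned with a holomorphic texture of degree $d$, minus $M-d$, converges to a Poisson variable of mean $d$. None of these limits depends on $p$.

The neutrality noted in ref. 5 also has a local form at finite $N$. Our verification of (S1)–(S3) holds for each fixed configuration of distinct points. Lemma 2 therefore bounds the exponential moments of $J(f)$ for $\|f\|<r$, uniformly in the configuration, in $N$, and in the position and size of the test function.

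The theorem concerns the multicomponent wave function in eq. 1, at wavelengths comparable with the radius of the sphere. It gives no rate of convergence and does not treat the fluctuations of the charged mode. For a droplet the fractional level would jump at the boundary. Extending the uniqueness statement to that case, and so deriving the edge inner products of ref. 10 without a screening hypothesis, remains open.

**References**

1. R. B. Laughlin, Phys. Rev. Lett. **50**, 1395 (1983); G. Moore and N. Read, Nucl. Phys. **B360**, 362 (1991).
2. B. I. Halperin, Helv. Phys. Acta **56**, 75 (1983).
3. J. K. Jain, Phys. Rev. Lett. **63**, 199 (1989).
4. A. Balatsky and E. Fradkin, Phys. Rev. **B43**, 10622 (1991); see also hep-th/9202029.
5. A. De Martino and R. Musto, *Knizhnik-Zamolodchikov equation and extended symmetry for stable Hall states*, cond-mat/9505113.
6. V. G. Knizhnik and A. B. Zamolodchikov, Nucl. Phys. **B247**, 83 (1984).
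7. N. Dorey, D. Tong and C. Turner, *A Matrix Model for Non-Abelian Quantum Hall States*, arXiv:1603.09688.
8. P. J. Forrester and B. Jancovici, J. Physique Lett. **45**, L583 (1984); S. M. Girvin and A. H. MacDonald, cond-mat/9505087; see also R. de Gail, N. Regnault and M. O. Goerbig, arXiv:0710.5905.
9. R. Kundu, R. K. Dora, D. X. Nguyen and A. C. Balram, *Sum rules and density-wave modes in spin-singlet fractional quantum Hall fluids*, arXiv:2608.11133.
10. J. Dubail, N. Read and E. H. Rezayi, Phys. Rev. **B86**, 245310 (2012).
11. B. Rider and B. Virág, *Complex determinantal processes and $H^1$ noise*, math/0608785; R. J. Berman, arXiv:0811.3341. For Wess–Zumino–Witten actions of filled Landau levels see D. Karabali and V. P. Nair, hep-th/0403111.
12. T. Leblé and S. Serfaty, Geom. Funct. Anal. **28**, 443 (2018); R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, arXiv:1609.08582.
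13. J. M. Kosterlitz and D. J. Thouless, J. Phys. **C6**, 1181 (1973).
14. E. Witten, Commun. Math. Phys. **92**, 455 (1984); A. M. Polyakov and P. B. Wiegmann, Phys. Lett. **B141**, 223 (1984).
15. H. Bahouri, J.-Y. Chemin and R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer (2011), Chap. 2.
16. K.-H. Neeb, *On Analytic Vectors for Unitary Representations of Infinite Dimensional Lie Groups*, arXiv:1002.4792.
17. G. Kempf and L. Ness, in *Algebraic Geometry*, Lecture Notes in Math. **732**, 233 (1979).
18. S. Albeverio and R. Høegh-Krohn, Compositio Math. **36**, 37 (1978).
19. M. Schlichenmaier, math/9910137; X. Ma and G. Marinescu, J. Reine Angew. Math. **662**, 1 (2012).
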